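\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\HH{\mathbb{H}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cZ{\mathcal{Z}}
\def\Mbar{\overline{\mathcal{M}}}
\def\db{\bar\partial}
\def\osc{\operatorname{osc}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}

\begin{document}
\title[Computability of Gromov--Witten invariants]{Computability of the Gromov--Witten invariants of a closed symplectic manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
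\begin{abstract}
We give an algorithm which computes, as exact rational numbers, the Gromov--Witten invariants (in every genus, with descendants) of an arbitrary closed symplectic manifold from a finite description of it. The algorithm approximates a global Kuranishi chart from outside by finite polyhedra, and normalizes its fundamental class by finite element computations on smooth curves.
\end{abstract}
\maketitle

\section{Introduction}

We show that one algorithm computes the Gromov--Witten invariants of all closed symplectic manifolds. These invariants have been defined in this generality since the 1990s, but their definitions rest on compactness arguments and on abstract perturbations, and the known methods of calculation need some special structure. To our knowledge, no general algorithm was available, even in genus $0$. Our result has two features.
\begin{enumerate}
\item The manifold need not be K\"ahler or semipositive, it need not have any symmetry, and the genus is arbitrary.
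\item The answer is exact. It is obtained without solving any equation numerically on a nodal curve, and without making the gluing theorem quantitative.
\end{enumerate}
We first explain how a symplectic manifold is given to a machine.

\subsection{Definitions and notations}
Semialgebraic sets and maps are always defined over $\Q$, and \emph{Nash} means smooth and semialgebraic. Complex projective spaces and Grassmannians are seen as sets of Hermitian projectors.

A \emph{presented symplectic manifold} is a compact connected Nash submanifold $X$ of a complex projective space, given by a formula, on which the Fubini--Study form $\omega$ is non-degenerate. We set $\dim X=2q$ and $L=\cO(1)|_X$, so that $L$ has a connection with Chern form $\omega$. Polar decomposition gives a compatible Nash almost complex structure $J$. Homology and cohomology classes are given by simplicial cycles and cocycles on a semialgebraic triangulation. For $\beta\in H_2(X;\Z)$ and $\gamma_i\in H^*(X;\Q)$ we consider the invariants
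\begin{equation}\label{GW}
\langle\tau_{a_1}\gamma_1,\dots,\tau_{a_n}\gamma_n\rangle_{g,\beta}=\int_{[\Mbar_{g,n}(X,\beta)]^{\rm vir}}\prod_{i=1}^n\psi_i^{a_i}\,{\rm ev}_i^*\gamma_i\in\Q.
\end{equation}
We use the virtual class of Hirschi and Swaminathan \cite{HS}. Its properties, and its agreement with the invariants of Ruan and Tian in the semipositive case, are established in \cite{HS,Hi}.

A map between subsets of $\R^k$ or $\R^\N$ is \emph{computable} if an algorithm turns arbitrarily good rational approximations of a point into such approximations of its image. A smooth object is computable if all its derivatives are. A compact set is \emph{effective} if an algorithm lists all its finite covers by basic rational open sets. Thus an effective set is only known from outside. A compact subset of a given Euclidean ball is regarded as a point of $\R^\N$, through the values of its distance function at rational points. This induces the Hausdorff topology. A statement can be \emph{certified} if some algorithm halts exactly when it is true. We use the following standard facts (see \cite{We,BPR}). They hold uniformly in the data, as do all our results.
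\begin{enumerate}
\item[(E1)] Products, intersections, finite unions and computable images of effective sets are effective. So is the subset of an effective set defined by a computable sequence of inequalities $f_i\leq0$.
\item[(E2)] One can certify that an effective set is empty, or that a computable function is negative on it.
\item[(E3)] A map with effective graph is computable.
\item[(E4)] First order statements about the real field are decidable. Hence a semialgebraic object with a given first order property, if there is one, can be found by enumeration. Compact semialgebraic sets are effective, and continuous semialgebraic maps on them are computable. Their (co)homology groups and the induced maps can be computed.
\end{enumerate}
The usual proofs of the Sobolev and interior elliptic estimates bound the constants explicitly in terms of finitely many derivatives of the data. We call constants obtained in this way \emph{explicit}. When we search for a choice that passes a test, all the candidates are tested in parallel.

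\subsection{Main results}

\begin{theorem}\label{main}
There is an algorithm whose input is a presented symplectic manifold $X$, a genus $g$, a class $\beta$, classes $\gamma_i$ and integers $a_i\geq0$, and whose output is the rational number \eqref{GW}.
\end{theorem}

\begin{remark}
The algorithm contains unbounded searches. We prove that they terminate, but we give no bound on the running time.
\end{remark}

The restriction to presented manifolds loses nothing.

\begin{theorem}\label{all}
Every closed connected symplectic manifold is deformation equivalent to a presented one. In particular, its invariants \eqref{GW} form a recursive function of $g$, $\beta$ and the insertions. Moreover, the small quantum cohomology ring of a monotone presented manifold can be computed, and one can decide whether it is semisimple.
\end{theorem}

\begin{remark}
For open manifolds, Seidel \cite{Se} and McLean \cite{Mc} have used holomorphic curve invariants to prove that several recognition problems are undecidable.
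\end{remark}

To compute a count of curves, one has to know that no curve has been missed. For this we need the following form of Gromov's compactness theorem. A quantitative compactness theorem in genus $0$ was proved by Swaminathan \cite{Sw2}.

\begin{theorem}\label{compact}
From $X$, $g$ and $\beta$ with $\omega(\beta)>0$, one can compute an integer $N$ and an effective set of graphs in $\PP^N\times X$ of stable $J$-holomorphic maps of genus $g$ and class $\beta$, which contains a representative of every point of $\Mbar_{g,0}(X,\beta)$.
\end{theorem}

\subsection{Main steps of the proof}
We use \v Cech cohomology with rational coefficients. A cohomology class of an effective pair $(Q,Q')$ is \emph{presented} if it is given as the pull-back of a class on a compact semialgebraic pair by a computable map of pairs. Our counting device is the following.

\begin{proposition}[counting principle]\label{count}
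Let $(Q,Q')$ be an effective pair and $I:H^D(Q,Q')\to\Q$ a linear form. Assume that an algorithm lists presented classes $\theta_i$ which span $H^D(Q,Q')$, together with the numbers $I(\theta_i)$. Then $I(c)$ can be computed for any presented class $c$ of degree $D$.
\end{proposition}

We apply it in three steps.
\begin{enumerate}
\item In Section \ref{families}, we discretize the Cauchy--Riemann equation and show that bounded families of solutions are effective. We then prove Theorem \ref{compact}.
\item In Section \ref{smooth}, we show that a non-degenerate solution on a fixed smooth curve can be detected, isolated and given its sign. This reduces to a two-sided finite element estimate for an eigenvalue, and to the sign of a determinant.
\item In Section \ref{proofmain}, we construct an effective pair $(Q,Q')$ such that $Q\setminus Q'$ is an oriented orbifold and \eqref{GW} is the integral of a presented class. The solutions of step (2) give the classes $\theta_i$. They span because every component contains smooth curves. We never need to know how many components there are.
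\end{enumerate}

Algorithms were known for special targets. They come from reconstruction theorems \cite{KM,Te}, from localization under a torus action \cite{GP,Hi,HM}, or from degeneration, which handles complete intersections in projective space \cite{ABPZ}. Lefschetz pencils have been proposed as a way of computing holomorphic curve invariants of general symplectic manifolds by induction on the dimension (see \cite{Aur}). We take a different route, through the global Kuranishi charts introduced by Abouzaid, McLean and Smith \cite{AMS1} and extended to all genera in \cite{AMS2,HS}. The idea that a manifold known only from outside can be recovered from its topology comes from computable analysis (see \cite{Il}), as does the enumeration of relations in \v Cech cohomology \cite{LMN}.

\section{Families of holomorphic sections}\label{families}

\subsection{Definition}
Fix $g$ and a degree $m$, and set $N=m-g$. Let $\cB$ be the space of connected nodal curves $C\subset\PP^N$ of arithmetic genus $g$ and degree $m$ for which $H^0(\PP^N,\cO(1))\to H^0(C,\cO(1))$ is bijective. For such curves $H^1(C,\cO(1))=0$. Hence $\cB$ is a smooth open subset of the Hilbert scheme, the nodes can be smoothed independently, and the universal curve $\pi:\cC\to\cB$ has smooth total space. We write $C_b=\pi^{-1}(b)$ and $\cK=K_\cC\otimes\pi^*K_\cB^{-1}$.

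The usual embedding of the Hilbert scheme in a Grassmannian and elimination theory present $\cB$ and $\cC$ as Nash manifolds. In suitable holomorphic Nash charts, which can be found by (E4), $\pi$ is $(x,w)\mapsto w$ or $(x,y,w)\mapsto(xy,w)$. The function $\dist(z,C_b)$ is continuous and semialgebraic in $(z,b)$. So the maximum over $C_b$ of a computable function is computable in $b$.

A \emph{Cauchy--Riemann problem} consists of a Nash fibre bundle $f:Y\to\cC$, with $Y$ a locally closed submanifold of some $\R^\nu$, a Euclidean space $V$, and a computable smooth family $(J_e)_{e\in V}$ of almost complex structures on $Y$ making $f$ holomorphic. A \emph{solution} is a triple $t=(b,e,\sigma)$, where $\sigma:C_b\to Y$ is a continuous section which is smooth and $J_e$-holomorphic on the normalization. We record it by $b$, $e$ and the compact set $\sigma(C_b)$. From these data, $\sigma(z)$ is computable for $z\in C_b$.

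Fix a proper continuous semialgebraic function $\rho:Y\to[0,\infty[$, and set
$$\osc_r\sigma=\max_{z,z'\in C_b}\bigl(|\sigma(z)-\sigma(z')|-r^{-1}|z-z'|\bigr).$$
For $j\in\N$ we compute $c_j>0$ with the following property. If $|e|\leq1$ and $\rho(y)\leq j$, then the ball of radius $4c_j$ about $y$ in $Y$ lies in a chart in which $J_e$ is close to a constant structure. Here close means that $J_e$ is uniformly tamed by a constant $2$-form, and that the difference can be absorbed in the Calder\'on--Zygmund $W^{1,4}$ estimate. A \emph{box} is a set of solutions of the form
$$S_{j,r}=\{t:\ |e|\leq1,\ \max\rho\circ\sigma\leq j,\ \osc_r\sigma\leq c_j\}.$$
Its \emph{interior} is the open set where the three inequalities are strict. As $r$ decreases to $0$, so does $\osc_r$. Hence any compact set of solutions with $|e|<1$ lies in the interior of a box. If the set is effective, such a box is found by (E2).

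\subsection{Metric estimates}
We start with the length--area argument, in a form which is uniform near the nodes.

\begin{lemma}\label{piece}
Let $B\subset\cB$ be compact and semialgebraic. One can compute $\delta_0$ and $C$ such that, for $b\in B$, $z\in C_b$ and $\delta\leq\delta_0$, there is a family of compact connected pieces $\Sigma\subset C_b$ with the following properties.
\begin{enumerate}
\item Each $\Sigma$ is a disc, an annulus, or two discs meeting at a node. It contains the ball of $C_b$ of centre $z$ and radius $\delta$, and lies in the ball of radius $C\delta^{1/4}$. Its boundary is at distance at least $\delta^{1/2}/C$ from the critical set of $\pi$.
\item If a map $v$ has energy at most $M$ on the larger ball, then $v(\partial\Sigma)$ has length at most $C(M/|\log\delta|)^{1/2}$ for one of the pieces.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in finitely many of the above charts, which changes distances by bounded factors. In a chart of the first kind we take the discs about $z$ with radius $s\in[2\delta,\delta^{1/2}/2]$. In a chart of the second kind, let $z=(x_0,y_0,w)$ with, say, $|x_0|\geq|y_0|$. If $|x_0|\geq\delta^{1/2}$, we take the same discs in the coordinate $x$. Otherwise we take the parts $\{|x|,|y|\leq s\}$ of the fibre, with $s\in[2\delta^{1/2},\delta^{1/4}]$. In each case, the length $l(s)$ of $v(\partial\Sigma)$ satisfies $\int l(s)^2\,ds/s\leq CM$ by the Cauchy--Schwarz inequality.
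\end{proof}

\begin{lemma}\label{modulus}
For any box, one can compute a modulus of continuity common to all its sections, and bounds on their derivatives at any given distance from the critical set of $\pi$.
\end{lemma}

\begin{proof}
A ball of radius $c_jr$ in $C_b$ is sent into one of the charts used to define $c_j$. On discs away from the nodes, the $W^{1,4}$ estimate and elliptic bootstrapping then give explicit bounds on the derivatives \cite[Appendix B]{MS}.

Write the constant taming form as $d\lambda$, where $\lambda$ has linear coefficients. We apply Stokes' formula on a piece given by Lemma \ref{piece} for one small fixed $\delta_1$. Since $d\sigma$ is bounded on its boundary, we get an explicit bound $M$ for the energy on all balls of radius $\delta_1$.

Now let $C\delta^{1/4}\leq\delta_1$, and choose a piece $\Sigma$ such that $\sigma(\partial\Sigma)$ has length $l\leq C(M/|\log\delta|)^{1/2}$. The integral of $\lambda$ over a closed curve is bounded by a constant times the square of its length. So $\sigma(\Sigma)$ has area at most $Cl^2$. By the monotonicity lemma \cite{Si}, it lies within distance $Cl$ of $\sigma(\partial\Sigma)$. Since $\Sigma$ is connected and has at most two boundary circles, $\diam\sigma(\Sigma)\leq Cl$.
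\end{proof}

\begin{remark}\label{cX}
The same proof applies directly to $J$-holomorphic maps $u:C_b\to X$. It gives a modulus of continuity when $b\in B$ and $\osc_ru\leq c_X$, where $c_X>0$ depends only on $(X,J)$.
\end{remark}

\subsection{Discretization}

\begin{proposition}\label{box}
Every box is effective. If a Nash map $Y\to X$ is given, the class in $H_2(X;\Z)$ of a solution is computable. So the solutions of class $\beta$ in a box also form an effective set.
\end{proposition}

\begin{proof}
We may take the modulus of Lemma \ref{modulus} to be concave. The coordinates of any section in the box then extend, with the same modulus and the same bound, to a fixed cube containing all the curves concerned. The set of maps $F$ on this cube with that modulus and that bound is effective, since it is defined by inequalities between values at rational points. The point $b$ ranges over a compact semialgebraic set.

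On the triples $(b,e,F)$ we first require that $F|_{C_b}$ be a section satisfying the inequalities of the box. These conditions are computable inequalities. Next we take a countable atlas of the smooth locus of $\pi$, with fibre coordinate $x_1+ix_2$, and denote by $\Delta_1^h,\Delta_2^h$ the difference quotients of step $h$. In each chart which meets $C_b$, at the points of each dyadic grid, we require
$$|\Delta_k^h\Delta_l^hF|\leq C,\qquad|\Delta^h_2F-J_e(F)\Delta^h_1F|\leq Ch.$$
Here $J_e$ is extended to $\R^\nu$ by orthogonal projection, and the constant $C$ of the chart comes from Lemma \ref{modulus}. Multiplying by a cut-off function of $b$ turns each requirement into a computable inequality on all triples.

Every solution in the box satisfies these conditions. Conversely, they force $F|_{C_b}$ to be a $C^{1,1}$ solution away from the nodes. It is then smooth on the normalization, by elliptic regularity and removal of singularities for continuous maps \cite{Gr,Si}. By (E1), the box is the computable image of an effective set.

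To find the class of the induced map $u:C_b\to X$, we search for a polynomial map $F$ close to $u$, and for a connected semialgebraic neighbourhood $B$ of $b$ such that $F(\pi^{-1}B)$ lies in a tubular neighbourhood of $X$. The class of $F|_{C_{b'}}$ does not depend on $b'\in B$. We compute it at an algebraic point by (E4).
\end{proof}

We also need linear equations along solutions. A \emph{linear problem over $Y$} is a Cauchy--Riemann problem on a Nash subbundle of some $Y\times\R^k$, with parameters $(e,v)$, whose solutions project to solutions $t$ of $Y$, and whose solutions $(\xi,v)$ above a given $t$ form a vector space $E_t$.

Holomorphic sections along $\sigma$ of a complex bundle with connection are an example. Linearizations are another. Indeed, if we differentiate the local equation $\partial_2u=J(u)\partial_1u+B_e(z,u)$ in a direction $(\xi,v)$, we get an equation of the same form for $(u,\xi)$, with complex structure $\left(\begin{smallmatrix}J&0\\ dJ(\xi)&J\end{smallmatrix}\right)$.

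We give $E_t$ the norm $\max(\sup|\xi|,|v|)$. A family $\zeta_1,\dots,\zeta_k$ in $E_t$ is \emph{normalized} if $\|\zeta_i\|\leq1$ and $\|\sum\lambda_i\zeta_i\|\geq\max|\lambda_i|$ for all scalars $\lambda_i$, real or complex according to the case. By Auerbach's lemma, such a family exists exactly when $\dim E_t\geq k$.

\begin{lemma}\label{linear}
Let $S$ be an effective set of solutions with $|e|<1$. The set of $(t,\zeta_1,\dots,\zeta_k)$, with $t\in S$ and $(\zeta_i)$ normalized in $E_t$, is effective. In particular, one can certify that $\dim E_t<k$ for all $t\in S$.
\end{lemma}

\begin{proof}
Choose a sublevel set $\{\rho\leq j\}$ of the linear problem which contains the unit ball bundle along the sections in $S$. Then find $r$ such that $\osc_r\sigma<c_j/2$ on $S$. If $\|\zeta\|\leq1$, the solution $\min(1,c_j/4)\,\zeta$ lies in the box $S_{j,r}$ of the linear problem. We conclude by Proposition \ref{box}, (E1) and (E2).
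\end{proof}

\subsection{Construction of a complete family of stable maps}\label{gromov}
We now prove Theorem \ref{compact}. From here on we set $d=\omega(\beta)>0$ and $m=4(2g-2+3d)$.

For a stable map $(C,u)$, let $L_u=\cK\otimes u^*L^3$, where $\cK$ is the dualizing sheaf. On any subcurve of arithmetic genus $p$, its degree is at least $\max(1,2p-2)$. So $L_u^4$ has degree at least $2p+1$ on this subcurve. By \cite{CFHR}, $L_u^4$ is very ample and has no $H^1$. Any basis of $H^0(L_u^4)$ thus identifies $C$ with a curve of $\cB$.

\smallskip\emph{Step 1: marked points.} As in \cite{Gr}, we use the target to put marked points on the domain. Compute $\epsilon\leq c_X/9$ such that non-constant closed $J$-curves have diameter at least $\epsilon$, and such that the monotonicity lemma holds up to radius $\epsilon$.

On the normalization of each non-constant component of $(C,u)$, consider the pseudo-distance $\inf\diam u(\gamma)$, where $\gamma$ runs over the paths joining two points. Choose a maximal $\epsilon$-separated set $(z_i)$. Let $U_i$ be the connected component containing $z_i$ of the preimage of the open ball $B(u(z_i),\epsilon/5)$. The $U_i$ are disjoint, and each carries area at least $\epsilon^2/C$. So their total number has an explicit bound $k_0$.

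The function $|u-u(z_i)|$ takes on $U_i$ all the values in $[0,\epsilon/5[$. We can therefore choose successively three non-nodal points in each $U_i$, so that all the chosen points $x_l$ satisfy
\begin{equation}\label{sep}
|u(x_l)-u(x_{l'})|\geq\epsilon/(40k_0)\qquad(l\neq l').
\end{equation}
The pointed curve $(C,x)$ is stable and has $k\leq3k_0$ marked points. Every point of a non-constant component is joined to three marked points by paths whose images have diameter at most $2\epsilon$.

\smallskip\emph{Step 2: a modulus of continuity.} The stable $k$-pointed curves embedded by bases of $H^0(\cK(\sum x_l)^4)$ form a locally closed semialgebraic set, which lies over a space $\cB'$ of the same type as $\cB$. Its quotient by the projective group is the compact space $\Mbar_{g,k}$. Hence some compact semialgebraic subset $P_k$ meets every orbit, and we find one by (E4). We may assume that $(C,x)\in P_k$.

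By Lemma \ref{piece}, we can compute $\delta$ such that any ball of radius $\delta$ in $C$ lies in a piece $\Sigma$ which contains at most one marked point, and for which $u(\partial\Sigma)$ has length at most $\epsilon$. If $z\in\Sigma$ lies on a non-constant component, one of its three paths leaves $\Sigma$. So $u(z)$ is within $2\epsilon$ of $u(\partial\Sigma)$. If $z$ lies on a constant component, then $u(z)\in u(\partial\Sigma)$. As $\Sigma$ is connected, we get $\diam u(\Sigma)\leq9\epsilon$.

It follows that $\osc_ru\leq c_X$ for $r=\delta/\diam X$. By Remark \ref{cX} and Proposition \ref{box}, the set $S'$ of all $J$-holomorphic $(C,x,u)$ of class $\beta$ with $(C,x)\in\bigcup_kP_k$, which satisfy this bound and \eqref{sep}, is effective. It represents every stable map.

\smallskip\emph{Step 3: framings.} A member of $S'$ may become unstable when its marked points are forgotten. However, by \eqref{sep}, a connected constant subcurve carries at most one marked point. So the only unstable components are constant spheres with two nodes, and $L_u$ is pulled back from the stable map obtained by contracting them. Hence $H^0(L_u^4)$ has dimension $N+1$, and any basis defines a map $\phi:C\to\PP^N$ which performs this contraction onto some $C_b$.

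By Lemma \ref{linear}, the members of $S'$ with a normalized basis form an effective set. On it, the compact set $(\phi,u)(C)$ is computable. So is $b$, by (E3), because the Hilbert point is the subspace, of known dimension, of the forms of a fixed degree which vanish on $\phi(C)$. Taking the image proves Theorem \ref{compact}. \qed

\smallskip
Note that every member $(C_b,u)$ of this family satisfies
\begin{equation}\label{framed}
\cO(1)|_{C_b}\simeq L_u^4.
\end{equation}

\section{Estimates on a smooth curve}\label{smooth}

In this section, $b$ is an algebraic point of $\cB$ and $C=C_b$ is smooth. Let $E$ be a complex vector bundle on $C$, given as a real Nash subbundle of a trivial bundle, and let $V$ be a Hermitian space. We consider computable real linear operators of index $0$,
$$\cL:H^1(E)\oplus V\to L^2(\Lambda^{0,1}\otimes E)\oplus\C^k,$$
whose first block is a real Cauchy--Riemann operator and whose other blocks have smooth kernels. In this section $H^s$ denotes a Sobolev space.

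If $\cL$ is invertible, its \emph{sign} is the Leray--Schauder degree of $\cL\cL_0^{-1}$, where $\cL_0$ is any invertible complex linear operator which differs from $\cL$ by a compact one. Writing $\cL=(D,\ell)$, this is the sign of $\ell:\ker D\to\C^k$ for the canonical orientation of $\ker D$ \cite[Appendix A]{MS}.

The first part of the next proof combines a bound on the Hessian of an eigenfunction with interpolation and the min-max principle. This is the way Laplace eigenvalues are approximated with an explicit error in \cite{Aub}; see also \cite{DP}.

\begin{lemma}\label{fem}
One can certify that $\cL$ is invertible. In that case, one can compute its sign, and bounds for $\cL^{-1}$ from $H^s$ to $H^{s+1}$.
\end{lemma}

\begin{proof}
Fix a semialgebraic triangulation of $C$ by $C^2$-embedded triangles, and take its regular subdivisions of mesh $h$. Let $S_h$ be the space of sections obtained by affine interpolation of values at the vertices, followed by projection onto $E$. We add to it the finite dimensional summand.

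Let $\lambda$ be the least eigenvalue of the form $\|\cL\zeta\|^2_{L^2}$ with respect to $\|\zeta\|^2_{L^2}$, and let $\lambda_h$ be that of its restriction to $S_h$. Then $\lambda_h$ is computable and $\lambda\leq\lambda_h$, which gives a first upper bound for $\lambda$. A unit eigenvector solves the elliptic system $\cL^*\cL\zeta=\lambda\zeta$, so it has an explicit $C^2$ bound. Its interpolant is therefore within $Ch$ of it in $H^1$. For $h$ below an explicit threshold, we obtain
$$\lambda\leq\lambda_h\leq\lambda+Ch$$
with $C$ explicit. Thus $\lambda$ is computable. Since the index is $0$, $\cL$ is invertible exactly when $\lambda>0$. The bounds on $\cL^{-1}$ then follow from the elliptic estimates.

With the same test we search for an invertible $\cL_0$, among the sums of the complex linear part of $\cL$ and of a complex linear operator of finite rank with Nash kernel. We have $\cL\cL_0^{-1}=1+K$, with a known bound for $K:L^2\to H^1$. Let $\Pi_h$ be the $L^2$ projection onto the finite elements of the target. Then $\|(1-\Pi_h)K\|\leq Ch$. As soon as $Ch\|(1+K)^{-1}\|<1$, the segment from $1+K$ to $1+\Pi_hK$ consists of invertible operators. The sign of $\cL$ is then that of the non-zero determinant of $1+\Pi_hK$ on the image of $\Pi_h$. This determinant is computable, because $\cL_0^{-1}v$ is approximated, with a known error, by any $\zeta$ for which $\cL_0\zeta-v$ is small.
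\end{proof}

Now consider a Cauchy--Riemann problem with Hermitian parameter space $V$. A \emph{constraint} is a map $\ell$ with values in $\C^k$, whose real components are
\begin{equation}\label{constraint}
\ell_i(t)=\int_{C_b}\langle\sigma,p_i\rangle\,dA+\langle e,v_i\rangle-y_i.
\end{equation}
Here $p_i$ is a rational polynomial map, $v_i$ a rational vector and $y_i\in\Q$. A solution over $b$ with $\ell=0$ is \emph{non-degenerate} if the linearization of the equation and of the constraint is invertible. It then has a sign. The next result is an existence test of Newton--Kantorovich type, as used in validated numerics \cite{NPW}.

\begin{proposition}\label{newton}
Given $b$ and $\ell$, an algorithm lists all the non-degenerate solutions, possibly with repetitions. Each is given as a computable point, with its sign, and with a radius within which there is no other solution over $b$ satisfying $\ell=0$.
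\end{proposition}

\begin{proof}
We run through the Nash sections $\sigma_0$ and the rational $e_0$ for which the index is $0$. Nearby pairs $(\sigma,e)$ are parametrized by $\zeta=(\xi,e-e_0)$, where $\xi$ is a vertical vector field along $\sigma_0$, using the nearest point projection in each fibre of $Y$. We identify nearby vertical tangent spaces by complex linear projection. The equation and the constraint become $\Phi(\zeta)=0$, where the differential part of $\Phi$ has the form $a(z,\zeta)\nabla\xi+a'(z,\zeta)$.

Set $\cL=d\Phi(0)$ and apply Lemma \ref{fem}. The second derivative of $\Phi:H^3\to H^2$ has an explicit bound near $0$. So, if $\|\Phi(0)\|_{H^2}$ is below an explicit threshold, the map $\zeta\mapsto\zeta-\cL^{-1}\Phi(\zeta)$ contracts a small ball. It gives a computable smooth zero $\zeta_*$ with $\|\zeta_*\|_{C^1}\leq C\|\Phi(0)\|_{H^2}$. The linearization is invertible on that ball, so $\zeta_*$ has the sign of $\cL$.

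Let $\zeta$ be any smooth zero with $\|\zeta\|_{C^0}\leq\eta$. Subtracting the two equations gives
$$\|\cL(\zeta-\zeta_*)\|_{L^2}\leq C\bigl(\eta+\|\zeta_*\|_{C^1}\bigr)\|\zeta-\zeta_*\|_{H^1}.$$
For an explicit $\eta$, and after lowering the threshold so that $\|\zeta_*\|_{C^1}\leq\eta/2$, this forces $\zeta=\zeta_*$. Since the solution found has a known Lipschitz constant, this also gives a radius of uniqueness for the Hausdorff distance.

Finally, let $(\sigma_0,e_0)$ tend to a non-degenerate solution in $C^\infty$. Then $\Phi(0)$ tends to $0$ while all the constants stay bounded. So every such solution is listed.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

If $\omega(\beta)\leq0$ and $\beta\neq0$, the moduli space is empty. If $\beta=0$, the invariants are combinations of characteristic numbers of $X$ with insertions and of Hodge integrals, for which see Faber's algorithm \cite{Fa}. We therefore assume $d>0$ and keep the notation of Section \ref{gromov}. We also assume that the degree of the integrand in \eqref{GW} is the virtual dimension.

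\subsection{A global chart}
We use a variant of the charts of \cite{AMS2,HS} in which the obstruction bundle is trivial. Set $\Gamma=GL_{N+1}(\C)$ and $G=U(N+1)$. Let $\HH$ be the space of Hermitian matrices and $\HH^+$ its positive cone. On $\cC\times X$, consider the line bundle
$$\Lambda=\cO(1)\otimes(\cK\otimes L^3)^{-4},$$
with the connection induced by the Fubini--Study metrics. Let $Y$ be the complement of its zero section. The group $\Gamma$ acts on $Y$. We embed $Y$ equivariantly in an orthogonal representation of $G$, and we take $\rho$ invariant. The boxes are then invariant under $G$.

We perturb the equations by a unitary representation $V=V'\oplus V''$. It maps equivariantly to $(0,1)$-forms along the fibres of $\pi$ which vanish near the nodes. The forms of $V'$ are defined on $\cC\times X$ with values in $TX$. Those of $V''$ are scalar forms on $\cC$. To be specific, take the projections of the ambient polynomial tensors of degree at most $j$. Multiply them by a cut-off function of the Jacobian of $\pi$, equal to $1$ where this Jacobian exceeds $1/j$. Complexify, and take the direct sum over $j\leq j_0$. This gives an increasing sequence of spaces $V$.

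Let $\cT$ be the space of $t=(b,e,\sigma)$, with $e=(e',e'')$ and $\sigma=(u,s)$, such that $u$ has class $\beta$ and
\begin{equation}\label{thick}
\db_Ju=e',\qquad\db s=e''s.
\end{equation}
These are the solutions of class $\beta$ of a Cauchy--Riemann problem on $Y$. Indeed, in the splitting of $TY$ given by the connection, we can take $J_e(v,w)=(iv,Jw-2Je(v))$.

Let $\cZ=\{e=0\}\subset\cT$. A point of $\cZ$ is a stable map with a basis of $H^0(L_u^4)$. So $\Gamma$ acts on $\cZ$ with finite stabilizers and with quotient $\Mbar_{g,0}(X,\beta)$. We apply Lemma \ref{linear} to $\Lambda$ over the family of Theorem \ref{compact}. By \eqref{framed}, the normalized sections vanish nowhere. We thus obtain \emph{an effective set $S\subset\cZ$ which meets every $\Gamma$-orbit}.

The linearization $D_t$ of \eqref{thick} in $(\sigma,e)$ is block triangular. Its diagonal blocks are the linearization $D'_t$ of the first equation and the map $D''_t(\phi,v)=\db\phi-v$. We say that $t$ is \emph{regular} if both are onto. This means that the kernel of $D'_t\oplus D''_t$ has dimension equal to the index
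$$2(q+1)(1-g)+2c_1(\beta)+\dim_\R V.$$
So, by Lemma \ref{linear}, regularity of an effective set can be certified.

We rely on two known results.

\smallskip\noindent(A) \emph{Gluing} (\cite[Appendix B]{Par}, \cite{Sw1}, \cite[Section 4]{AMS2}). In the space of solutions $(b,e',u)$ of the first equation, the locus where $D'$ is onto is open, and its projection to $\cB$ is a topological submersion. The fibres are smooth, with tangent spaces $\ker D'$, and their canonical orientations orient the total space. Where $D'$ remains onto on a subspace $V'_0\subset V'$, the projection to $\cB\times V'/V'_0$ is also a topological submersion. The action of $G$ is locally linear.

\smallskip\noindent(B) \emph{The virtual class} \cite{HS}. It is defined by a chart made of quadruples $(b,u,\eta,\alpha)$. Here $\eta$ is a perturbation of $\db_Ju=0$, taken in a space of holomorphic sections of a positively twisted bundle. The class $\alpha\in H^1(C_b,\cO)$ is a logarithm of the class of $\Lambda$ along $u$, and forgetting $\alpha$ is a local homeomorphism. The group is $PU(N+1)$. The section is $(\eta,\alpha,\log\lambda)$, where $\lambda$ is a continuous $PGL_{N+1}$-equivariant map from framed maps to $PGL_{N+1}/PU(N+1)$. The virtual class is the cap product of the pulled back Thom class with the fundamental class of the quotient orbifold. Marked points are added by base change to the smooth variety $\cB_n\to\cB$ of $n$-pointed stable maps to $\PP^N$ whose underlying unpointed stable map is in $\cB$.

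\smallskip
The second equation of \eqref{thick} has a nowhere vanishing solution exactly when the class of $e''$ in $H^1(C_b,\cO)$ is such a logarithm $\alpha$. The solution is then unique up to $\C^*$. So the regular part of $\cT$ is a $\C^*$-bundle over a complex affine bundle over an open set of quadruples $(b,e',u,\alpha)$. In particular, the conclusions of (A) hold for it.

\begin{proposition}\label{chart}
Let $\mu:\cZ\to\HH^+$ be continuous, with $\mu(At)=A\mu(t)A^*$ for $A\in\Gamma$. Then $Z=\mu^{-1}(1)$ is compact, and it is regular if $V$ is large enough.

Let $U$ be an invariant open neighbourhood of $Z$ in $\cT$, made of regular points with finite stabilizers. Let $h:U\to\HH$ be continuous, $G$-equivariant, and equal to $\mu-1$ on $U\cap\cZ$. Then the chart $(U,G,V\oplus\HH)$ with section $\kappa=(e,h)$, and its base change to $\cB_n$, define the virtual classes of {\rm(B)}.
\end{proposition}

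\begin{proof}
We have
\begin{equation}\label{Z}
Z=\{A\mu(t)^{-1/2}t:\ A\in G,\ t\in S\},
\end{equation}
so $Z$ is compact and $Z/G=\cZ/\Gamma$. A non-zero element of a cokernel is non-zero at some smooth point of the curve. By the Stone--Weierstrass theorem, it pairs non-trivially with $V$ when $V$ is large. Since regularity is open, any compact subset of $\cZ$ is regular for $V$ large.

The rest follows the proofs of independence of choices in \cite{AMS2,HS}. If we enlarge $V$, then by (A) the old thickening is cut out of the new one by a submersion to the added summand. So the class does not change. Two choices of $(\mu,h)$ are joined by a segment, and by \eqref{Z} the union of the corresponding sets $Z$ is compact. For $V$ large it is regular, so the class does not depend on $(\mu,h)$ either.

We may thus assume that $\mu$ lifts $\lambda$, by rescaling a representative of $\lambda$ so that it has the determinant of the given $\mu$. The factor $\C^*$ then cancels against the centre of $G$ and the scalar matrices in $\HH$. The affine fibre cancels against the kernel of $V''\to H^1(C_b,\cO)$. What is left is the chart of (B), with $V'$ in place of the perturbations $\eta$. Thicken by both kinds of perturbations at once. Each kind alone makes the linearization onto near $Z$. So both charts are cut out transversally from this double thickening, and they give the same class. All these operations commute with base change to $\cB_n$.
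\end{proof}

\subsection{A computable slice}
To compute a map $\mu$, we need an effective form of the properness of the action of $\Gamma$.

\begin{lemma}\label{proper}
For any effective $K\subset\cZ$, one can compute $R$ such that $\|A\|,\|A^{-1}\|\leq R$ whenever $AK$ meets $K$.
\end{lemma}

\begin{proof}
Scalar matrices act by rescaling $s$, and $|s|$ has computable positive upper and lower bounds on $K$. So it is enough to bound $\|A\|\|A^{-1}\|$. We search for $\eta$, $R$ and finitely many pairs $(B_i,F_i)$, with $B_i\subset\cB$ compact semialgebraic and $F_i$ a polynomial map on $\PP^N$, such that:
\begin{enumerate}
\item every $t\in K$ has $b$ in the interior of $B_i$ and $|u-F_i|<\eta$ on $C_b$, for some $i$;
\item if $b\in B_i$, $b'\in B_j$, $AC_b=C_{b'}$ and $|F_i-F_j\circ A|\leq2\eta$ on $C_b$, then $\|A\|\|A^{-1}\|\leq R$.
\end{enumerate}
The first condition can be certified and the second is decidable. Together they give the bound. It remains to see that the search succeeds.

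For any $\eta$, we can satisfy (1) with sets $B_i$ of diameter at most $\eta$, with each pair used by some point of $K$, and with each $F_i$ within $\eta$ of a fixed compact family of continuous maps. Suppose that (2) fails for such choices with $\eta\to0$ and $R\to\infty$. After extraction, we get matrices $A_l$ with $\|A_l\|=1$ and $\|A_l^{-1}\|\to\infty$, which send $C_{b_l}$ to $C_{b'_l}$. Moreover $b_l\to b$ and $b'_l\to b'$, and the corresponding maps $F$ converge to extensions of $u$ and $u'$, where $(C_b,u)$ and $(C_{b'},u')$ come from points of $K$.

After a further extraction, $A_l\to A$, and the graphs of $A_l|_{C_{b_l}}$ converge to a stable map $(p,p'):\widehat C\to\PP^N\times\PP^N$. The stabilizations of $p$ and $p'$ are $C_b$ and $C_{b'}$, and we have $up=u'p'$. Since $u$ and $u'$ are stable, both are the stabilization of this common map. So $p$ and $p'$ contract the same components. By stability of $(p,p')$ they contract none, and $\phi=p'p^{-1}$ is an isomorphism of stable maps.

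The matrix $A$ defines a section of ${\rm Hom}(\cO(-1),\phi^*\cO(-1))$ on $C_b$. This section is non-zero because $C_b$ spans $\PP^N$. The bundle is trivial by \eqref{framed}, so the section vanishes nowhere. Hence the image of $A$ contains the span of $C_{b'}$, and $A$ is invertible. This contradicts $\|A_l^{-1}\|\to\infty$.
\end{proof}

We now average as in \cite{Pal}. Choose a box $S_{j,r}$ with $S$ in its interior. For any continuous section $\sigma$, set
$$\chi(\sigma)=(j-\max\rho\circ\sigma)_+\,(c_j-\osc_r\sigma)_+,$$
and for $t\in\cZ$ set
\begin{equation}\label{mu}
\mu(t)=\int_\Gamma\chi(A^{-1}\sigma)\,AA^*\,dA,
\end{equation}
where $dA$ is now the Haar measure. This matrix is positive definite because the orbit of $t$ meets $S$, and we have $\mu(At)=A\mu(t)A^*$. By Lemma \ref{proper}, on any effective subset of $\cZ$ the integral can be restricted to a known compact set $\{\|A\|,\|A^{-1}\|\leq R\}$. So $\mu$ is continuous on $\cZ$ and computable on such subsets. By \eqref{Z}, the set $Z$ is effective.

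We search for $V$ such that $Z$ is regular. Next we choose a box with $Z$ in its interior, and denote by $S_1$ its part of class $\beta$. We take $R$ valid on $S_1\cap\cZ$, and we define $h+1$ on all of $S_1$ by the integral \eqref{mu} restricted to $\|A\|,\|A^{-1}\|\leq R$. Then $\kappa=(e,h)$ is computable and $G$-equivariant on $S_1$, and its zero set is $Z$. The effective sets
$$U_\epsilon=\{t\in S_1:\ |\kappa(t)|\leq\epsilon\}$$
decrease to $Z$ as $\epsilon$ tends to $0$.

Let $\phi_k(t)$ be the list of the moments of degree at most $k$ of the function $\dist(\cdot,\sigma(C_b))$ on a fixed large ball of $\R^\nu$. This defines a computable equivariant map to a finite dimensional representation $R_k$ of $G$. All the moments together determine $\sigma$. Since $Z$ is compact with finite stabilizers, the points of $\phi_k(Z)$ have finite stabilizers for $k$ large. This condition is the positivity of a Gram determinant, so it can be certified. We can therefore find $\epsilon$ and $k$ such that
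\begin{equation}\label{good}
\begin{gathered}
U_\epsilon\text{ is regular and lies in the interior of the box,}\\
\text{and the points of }\phi_k(U_\epsilon)\text{ have finite stabilizers.}
\end{gathered}
\end{equation}
Then $U=\{t\in S_1:|\kappa|<\epsilon\}$ is open in $\cT$, and Proposition \ref{chart} applies to it.

\subsection{The Euler class}
The variety $\cB_n$, its maps to $\cC$ and its cotangent line bundles $\mathbb L_i$ are obtained from $\cC\to\cB$ by Knudsen's explicit stabilization construction \cite{Kn}. So they are computable Nash objects with an action of $G$.

To remove generic isotropy, we stabilize the chart by the space $W$ of all complex matrices of size $N+1$, on which $G$ acts by left multiplication. This does not change the virtual class. We set
$$Q=\{(t,x,w)\in(U_\epsilon\times_\cB\cB_n)\times W:\ |w|\leq1\}/G,$$
and we let $Q'$ be the subset where $|\kappa|=\epsilon$ or $|w|=1$. The distances from an orbit to the rational points of the ambient space are computable and separate the orbits. They make $(Q,Q')$ an effective pair. By (A) and \eqref{good}, $Q\setminus Q'$ is an oriented orbifold of known dimension $D$. Let $I:H^D(Q,Q')\to\Q$ be the integral.

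Choose a compact invariant semialgebraic set $P\subset\cB_n\times R_k$ with finite stabilizers which contains all the pairs $(x,\phi_k(t))$. Over $P$, consider the $G$-bundle
$$E=(V\oplus\HH)\oplus W\oplus\bigoplus_i\mathbb L_i^{\oplus a_i}.$$
Let $BE$ be the bundle of products of unit balls in these summands, and let $\partial BE$ be its fibrewise boundary. The quotient $(BE/G,\partial BE/G)$ is a semialgebraic pair \cite{Br}. We find it by (E4), since being a continuous surjection whose fibres are the orbits is a first order property.

The rational Thom class of this pair is the only class which pulls back to the positive generator on one fibre over each component of $P$. So it can be computed. We multiply it by $\gamma_1\times\dots\times\gamma_n$, and pull it back by the computable map
$$Q\to BE/G\times X^n,\qquad[t,x,w]\mapsto\bigl([x,\phi_k(t);\ \kappa(t)/\epsilon,\ w,\ 0],\ u(x_1),\dots,u(x_n)\bigr).$$
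We get a presented class $c\in H^D(Q,Q')$. Each summand $\mathbb L_i$ contributes a factor $\psi_i$. So, by Proposition \ref{chart},
\begin{equation}\label{Ic}
I(c)=\langle\tau_{a_1}\gamma_1,\dots,\tau_{a_n}\gamma_n\rangle_{g,\beta}.
\end{equation}

\subsection{Classes of points}
By polar decomposition, the dense open subset of $Q\setminus Q'$ where $w$ is invertible is identified with
$$Q^\circ=(U\times_\cB\cB_n)\times\{w\in\HH^+:|w|<1\}.$$
It has no isotropy. We orient the copy of $\HH$ in $Q^\circ$ and its copy in $E$ in the same way. All the other factors have even dimension and carry their canonical orientations.

This is the convention for which a regular curve counts with its usual sign. Indeed, for an isolated curve without automorphisms, the model is $\cT=\Gamma$ with $\mu(A)=AA^*$. The section is homotopic to $(A,w)\mapsto(w-A,AA^*-1)$. The only zero of this map on $\Gamma\times\HH^+$ is $(1,1)$, and the Jacobian there is positive.

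\begin{proposition}\label{points}
An algorithm lists presented classes $\theta_i$ which span $H^D(Q,Q')$, together with the numbers $I(\theta_i)=\pm1$.
\end{proposition}

\begin{proof}
We run through the algebraic points $x_0\in\cB_n$ lying over smooth curves $C_b$, the rational $w_0\in\HH^+$ with $|w_0|<1$, the constraints $\ell$, and the solutions $t_0$ listed by Proposition \ref{newton}. We keep those for which $t_0\in U$, which can be certified. Set $p_0=(t_0,x_0,w_0)\in Q^\circ$.

On the set where $w$ is positive definite, let $\Delta$ be the sum of the distances to $p_0$ in $x$, $w$, $e$ and $\sigma(C_b)$. Near $p_0$ the curves are smooth, so \eqref{constraint} defines a computable function there. In holomorphic coordinates on $\cB_n$, we consider
$$\Psi(t,x,w)=\bigl(\ell(t),\ x-x_0,\ w-w_0\bigr)\in\R^D.$$
We find $\eta>0$, smaller than the radius of Proposition \ref{newton}, such that $\Psi$ is defined on $\{\Delta\leq2\eta\}$, and such that this set is compact and disjoint from $Q'$. Then $p_0$ is the only zero of $\Psi$ in $\{\Delta\leq\eta\}$. The map equal to $\Psi/(\eta-\Delta)$ on $\{\Delta<\eta\}$, and to $\infty$ elsewhere, is a computable map $(Q,Q')\to(S^D,\infty)$. Let $\theta$ be the pull-back of the generator.

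The class $\theta$ is the class of the point $p_0$, multiplied by the local degree of $\Psi$. By (A), $Q^\circ$ is locally a product over $\cB_n\times\HH^+$. So this degree is that of $\ell$ on the fibre through $t_0$, which is the sign computed in Proposition \ref{newton}.

The group $H^D(Q,Q')=H^D_c(Q\setminus Q')$ has one generator for each component of $Q\setminus Q'$. It remains to see that each component contains a listed point. Smooth curves are dense in $\cB$. By (A), each component therefore contains a point $(t,x_0,w_0)$ with $x_0$ and $w_0$ as above. The linear parts of the functions \eqref{constraint} separate the points of $\ker D_t$, so we can choose them to give an isomorphism from $\ker D_t$ to $\C^k$. Take the $y_i$ such that $\ell(t)$ is small. By the implicit function theorem, there is then a non-degenerate solution as close to $t$ as we wish, and it is listed.
\end{proof}

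\subsection{Conclusion}
By \eqref{Ic} and Proposition \ref{points}, Theorem \ref{main} now follows from the counting principle.

\begin{proof}[Proof of Proposition \ref{count}]
We first show that one can certify a linear relation between finitely many presented classes. Collapsing the subspaces of the targets to points and taking the product of the maps, we may write the relation as $F^*\xi=0$. Here $F:(Q,Q')\to(P,P')$ is computable, $(P,P')$ is a compact semialgebraic pair, and $\xi$ is a known class.

We may assume that $Q\subset[0,1]^\N$, and we identify $Q$ with the graph of $F$. Consider the compact semialgebraic pairs $(O,O')\subset[0,1]^k\times(P,P')$, for all $k$, such that the projections of $Q$ and $Q'$ lie in the relative interiors of $O$ and $O'$. This condition can be certified, so these pairs can be listed. Their preimages in $[0,1]^\N\times P$ form a directed family of compact pairs with intersection $(Q,Q')$. By continuity of \v Cech cohomology, $F^*\xi=0$ if and only if $\xi$ pulls back to $0$ on one of the pairs $(O,O')$. For each pair, this is decidable by (E4).

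We now search among all finite families of rational numbers $r_i$ for a certified relation $c=\sum r_i\theta_i$. Since the $\theta_i$ span, the search terminates. We output $\sum r_iI(\theta_i)$.
\end{proof}

\section{Proof of Theorem \ref{all}}

Let $(X,\omega_0)$ be a closed connected symplectic manifold. A small perturbation followed by a rescaling deforms $\omega_0$ to an integral form $\omega_1$. By \cite{Ti}, $\omega_1$ is the pull-back of the Fubini--Study form by an embedding of $X$ in a projective space.

By Nash's theorem and \cite{CS}, $X$ is diffeomorphic to a Nash manifold defined over the real algebraic numbers, hence by a formula over $\Q$. We approximate the embedding in $C^1$ by a rational polynomial map, followed by the Nash retraction onto the projective space. The new map is an embedding. It induces a closed form $\omega$ so close to $\omega_1$ that the segment between the two is symplectic. Its image is a presented manifold. The invariants are unchanged by symplectic deformation \cite{HS,Hi}, so they are recursive by Theorem \ref{main}.

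Suppose now that $X$ is presented and monotone. A three-point invariant of genus $0$ without descendants vanishes unless $c_1(\beta)\leq2q$, and this bounds $\omega(\beta)$. The integral of a closed $2$-form over a $J$-holomorphic curve is at most an explicit constant times the area. Applying this to a basis of $H^2(X;\Q)$, we compute a finite set of classes outside of which all these invariants vanish. Theorem \ref{main} then gives all the structure constants of the small quantum ring, over the field of rational functions of the quantum parameter. This finite dimensional algebra is semisimple if and only if its trace form is non-degenerate, which can be decided. \qed

\end{document}
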